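\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hi}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\begin{document}
\title[Uniformization of Riemannian foliations]{Uniformization of smooth Riemannian foliations on compact K\"ahler manifolds}
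\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fazoli, Melo and Pereira proved that a fibration over a curve whose fibers have smooth support has good orbifold base if the total space is a compact K\"ahler surface or a projective threefold. They predicted the same for all compact K\"ahler manifolds. We prove this, in every dimension and every codimension, as a case of a general theorem: a smooth holomorphic foliation with an invariant transverse metric on a compact K\"ahler manifold lifts to the universal covering as a fiber bundle with simply connected fibers. The same method shows that every connected component of the moduli stack of polarized non-uniruled manifolds is the quotient of a complex space by a discrete group.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{FMP}, Fazoli, Melo and Pereira went through Brunella's list \cite{Bru} of smooth foliations on compact complex surfaces and determined those which are transversely projective. For a fibration with multiple fibers, this happens exactly when the orbifold base is good, that is, when it is the quotient of a manifold by a discrete group. Bad bases do occur on Hopf surfaces. They showed that there are none on compact K\"ahler surfaces or on projective threefolds, and stated their belief that there are none on any compact K\"ahler manifold. Our aim is to prove a uniformization theorem which contains this statement.

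The theorem concerns smooth holomorphic foliations $\F$, of any codimension, which are Riemannian: their holonomy preserves a metric on the normal bundle. The leaves need not be compact. When the ambient manifold $X$ is compact and K\"ahler, Theorem \ref{T:main} says that \emph{the fundamental group of every leaf injects into $\pi_1(X)$, and on the universal covering of $X$ the leaves are the fibers of a holomorphic submersion onto a complete, simply connected K\"ahler manifold}. In the usual terminology, $\F$ is developable.

It follows that the leaf space of a smooth foliation with compact leaves on a compact K\"ahler manifold is always a good orbifold, and that all multiple fibers disappear on an \'etale covering, see Theorem \ref{T:compact}. The case of codimension one, Corollary \ref{C:FMP}, answers the question of \cite{FMP}. In that case the covering can be taken finite. In higher codimension we do not know whether it can.

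The earlier results known to us make additional assumptions. Claudon and Touzet \cite{CT} study developability for transversely K\"ahler foliations under a negativity assumption on the transverse Ricci curvature, on manifolds which need not be K\"ahler. For compact leaves, \cite[Theorem 1.4]{DPPT} treats foliations with a holomorphic complement, and Druel \cite[Theorem 1.1]{Dru} treats transversely projectively flat foliations of codimension at least two. For a projective manifold fibered over $\Pj^1$ with only one singular fiber, Pieloch \cite{Pie} constructs a section by symplectic methods, so this fiber is not multiple. For a proper submersion, the injectivity of the fundamental group of the fiber is a known property of Hamiltonian fibrations, see \cite{LMP}.

The idea is easiest to see for a fibration over a curve. The monodromy around a multiple fiber is a diffeomorphism of the general fiber without fixed points. If the base is bad, a non-trivial power of one such monodromy, still without fixed points, is isotopic to the identity. In \cite{FMP}, the Lefschetz formula is used at this stage to show that the Euler characteristic of the fiber vanishes, and the classification of curves and surfaces takes over. We observe that the K\"ahler form makes the isotopy Hamiltonian, and Hamiltonian diffeomorphisms of closed manifolds have fixed points whatever the Euler characteristic. To deal with non-compact leaves, we work on a K\"ahler compactification of the bundle of transverse frames, and confine pseudoholomorphic spheres to a leaf by means of a closed transverse form.

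The method also applies to families over a moduli stack, where the isotropy groups no longer act freely on the fibers. Theorem \ref{T:moduli} states that \emph{the universal covering of each component of the moduli stack of polarized non-uniruled manifolds is a complex space}. Thus all these manifolds have a Teichm\"uller space carrying a universal family. For curves, abelian varieties and K3 surfaces, one obtains it by marking the cohomology. This does not work in general, because automorphisms may act trivially on cohomology \cite{MN}. Markings by diffeomorphisms require that no non-trivial automorphism be isotopic to the identity, see \cite[Section 1.4]{Cat}. We need no hypothesis of this kind.

\section{Riemannian foliations}

\subsection{Foliations}
Manifolds are connected. As in \cite{FMP}, a smooth foliation $\F$ on a complex manifold $X$ is a holomorphic foliation without singularities. Differentiable objects will be called $C^\infty$. We write $T_\F$ and $N$ for the tangent and normal bundles, $r$ and $q$ for their complex ranks, which we assume positive, and $J$ for the complex structure. A chart of $\F$ is a holomorphic submersion $\varphi:U\to V\subset\C^q$ with connected fibers, called plaques, which defines $\F$ on the open set $U$.

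A differential form is \emph{basic} if in every chart it is pulled back from $V$. A vector field is \emph{foliate} if in every chart it projects to $V$. A time-dependent vector field is foliate if, and only if, its flow preserves the foliation. We will use two elementary facts, valid for all $C^\infty$ foliations. A foliate vector field which is tangent to a leaf at one point is tangent to that leaf everywhere. A $C^\infty$ map whose image lies in a leaf is $C^\infty$ as a map to the leaf.

\begin{dfn}
A smooth foliation $\F$ is Riemannian if the real vector bundle $N$ carries a $C^\infty$ metric which is invariant by holonomy.
\end{dfn}

No relation is required between this metric and a K\"ahler metric on $X$. After averaging under $J$, the metric is Hermitian. Its fundamental form $\theta$ is a basic real $(1,1)$-form, which is semipositive with kernel $T_\F$. We call such a form a \emph{transverse Hermitian form}.

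Linear foliations on tori, transversely hyperbolic foliations, and Riccati foliations with unitary monodromy are Riemannian. So are the following foliations.

\begin{example}[Compact leaves]\label{E:compact}
Let $\F$ be a smooth foliation on a compact K\"ahler manifold. Assume that all the leaves are compact, or that one leaf is compact with finite holonomy. Then the leaf space is a compact complex orbifold and $\F$ is Riemannian.
\end{example}
\begin{proof}
Every leaf is compact with finite holonomy, by \cite{EMS} in the first case and by \cite{Per} in the second. By Reeb's stability theorem, the leaf space is a Hausdorff orbifold whose charts are the quotients of small transversals by the holonomy groups. A Hermitian metric on this orbifold pulls back to an invariant metric on $N$.
\end{proof}

\subsection{Transverse frames}\label{S:frames}
For the rest of this section, $\F$ is a Riemannian foliation on a compact K\"ahler manifold $(X,\omega)$, and $\theta$ is a transverse Hermitian form. Let $\pi:P\to X$ be the principal $U(q)$-bundle of unitary isomorphisms $p:\C^q\to N_x$. It is compact and connected. In a chart we have $P|_U=U\times_V P_V$, where $P_V$ is the bundle of unitary frames of the Hermitian manifold $V$. The projections to the manifolds $P_V$ define a $C^\infty$ foliation $\G$ on $P$, whose leaves are coverings of the leaves of $\F$. The closed form
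\[
\eta=\pi^*\omega
\]
is non-degenerate on the leaves of $\G$.

Let $\xi=(v,a)\in\C^q\oplus\mathfrak u(q)$. On $P_V$, take at each point $p$ the horizontal lift of $p(v)$ for the Chern connection, and add the fundamental vector field of $a$. The vector fields obtained in this way trivialize the tangent bundle of $P_V$, and are preserved by holomorphic isometries. Hence there is a unique vector field $Z_\xi$ on $P$ which projects to the field associated with $\xi$ in every chart and satisfies
\begin{equation}\label{E:orth}
\eta(Z_\xi,w)=0\qquad\text{for every } w\in T_\G .
\end{equation}
The fields $Z_\xi$ are foliate, depend linearly on $\xi$, and trivialize a complement of $T_\G$. The field $Z_{(0,a)}$ is the fundamental vector field of $a$ on $P$, since the latter lies in the kernel of $d\pi$ and so satisfies \eqref{E:orth}.

In particular, $\G$ is transversely parallelizable. By Molino's theorem \cite[Chapter 4]{Mol}, the closures of its leaves are the fibers of a $C^\infty$ fiber bundle $\kappa:P\to P_0$ over a compact manifold. The basic functions on $P$ are the pull-backs of functions on $P_0$.

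\subsection{Transverse K\"ahler forms}
When $\F$ is given by a proper submersion, integration of $\omega^{r+1}$ along the fibers gives a K\"ahler form on the base. This classical construction has the following substitute.

\begin{lemma}\label{L:closed}
A Riemannian foliation on a compact K\"ahler manifold admits a closed transverse Hermitian form.
\end{lemma}
\begin{proof}
If $q=1$, every basic $2$-form is closed. Assume $q\ge2$. The volume form $\omega^r\wedge\theta^q$ and the Haar measure of $U(q)$ define a $U(q)$-invariant positive $C^\infty$ density $\mu$ on $P$. For $f\in C^\infty(P)$ set
\[
\Av f=\kappa^*\left(\frac{\kappa_*(f\mu)}{\kappa_*\mu}\right).
\]
This is a basic $C^\infty$ function. The operator $\Av$ commutes with $U(q)$, preserves positivity, and satisfies $\int_P (\Av f)\,b\,\mu=\int_P f\,b\,\mu$ for every basic function $b$.

A real $k$-form $\alpha$ on the bundle $N$ is the same as a $U(q)$-equivariant function from $P$ to the space of real $k$-forms on $\C^q$. The form is basic exactly when the function is. Applying $\Av$ to the coefficients, we obtain a basic form $\Av\alpha$ such that
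\begin{equation}\label{E:av}
\int_X \Av\alpha\wedge\beta\wedge\omega^r=\int_X\alpha\wedge\beta\wedge\omega^r
\end{equation}
for every basic form $\beta$ of degree $2q-k$.

Write $\omega=\omega'+\omega''$ according to the orthogonal decomposition $T_X=T_\F\oplus T_\F^\perp$. Then $\omega''$ is a positive $(1,1)$-form on $N$, and so $\theta'=\Av\omega''$ is a transverse Hermitian form. Let $\beta$ be a basic form of degree $2q-3$. For degree reasons, $d\beta\wedge\omega^{r+1}=(r+1)\,\omega''\wedge d\beta\wedge\omega^r$. Stokes' theorem and \eqref{E:av} give
\[
\int_X d\theta'\wedge\beta\wedge\omega^r=-\int_X\theta'\wedge d\beta\wedge\omega^r=-\frac1{r+1}\int_X d\beta\wedge\omega^{r+1}=0 .
\]
The Hodge star $\star$ of $(N,\theta)$ preserves basic forms. Taking $\beta=\star\, d\theta'$, we get $d\theta'=0$.
\end{proof}

\subsection{A K\"ahler manifold containing the frames}

\begin{lemma}\label{L:Y}
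There is a compact K\"ahler manifold $Y$, with a smooth Riemannian foliation, which contains $P$ as a submanifold in such a way that the leaves of $\G$ are leaves of that foliation. Moreover, $\eta$ extends to a closed $2$-form on $Y$ which is K\"ahler on every leaf.
\end{lemma}
\begin{proof}
Let $Y$ be the bundle of lines in $\Hom(\C^q,N)\oplus\mathcal O_X$. It is K\"ahler, being the projectivization of a vector bundle over a compact K\"ahler manifold, and $p\mapsto[p:1]$ embeds $P$ in it. In a chart, $Y|_U=U\times_V Y_V$, where $Y_V$ is the bundle of lines in $\Hom(\C^q,T_V)\oplus\mathcal O_V$. The projections to the manifolds $Y_V$ define a smooth foliation which extends $\G$.

The metric of $V$, its Chern connection and the Fubini--Study metrics of the fibers determine a metric on $Y_V$. This construction is preserved by holomorphic isometries, so the foliation is Riemannian. The projection $Y\to X$ maps its leaves locally biholomorphically to leaves of $\F$, and the pull-back of $\omega$ is the required form.
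\end{proof}

\section{Hamiltonian isotopies}

\subsection{Parallel transport}
The following computation is the integrated form of the curvature identity for symplectic fibrations, see \cite[Chapter 1]{GLS}. It expresses that parallel transport along a contractible loop is Hamiltonian.

\begin{lemma}\label{L:transport}
Let $\eta$ be a closed $2$-form on a manifold $Q$, let $L$ be a manifold, and let $\Psi_{s,t}:L\to Q$, $(s,t)\in[0,1]^2$, be a $C^\infty$ family of maps. Assume that $\Psi_{s,0}$ does not depend on $s$, and that $\eta(\partial_t\Psi_{s,t},d\Psi_{s,t}(w))=0$ for every vector $w$ tangent to $L$. Then
\[
\eta\big(\partial_s\Psi_{s,1},d\Psi_{s,1}(w)\big)=dk_s(w),\qquad\text{where } k_s=\int_0^1\eta(\partial_s\Psi_{s,t},\partial_t\Psi_{s,t})\,dt .
\]
\end{lemma}
\begin{proof}
By the second assumption, the pull-back of $\eta$ to $L\times[0,1]^2$ has the form
\[
\eta_{s,t}+ds\wedge\beta_{s,t}+k_{s,t}\,ds\wedge dt ,
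\]
where $\eta_{s,t}=\Psi_{s,t}^*\eta$, $\beta_{s,t}=\eta(\partial_s\Psi_{s,t},d\Psi_{s,t}(\cdot))$ and $k_{s,t}=\eta(\partial_s\Psi_{s,t},\partial_t\Psi_{s,t})$. Since it is closed, $\partial_t\beta_{s,t}=dk_{s,t}$ as forms on $L$. By the first assumption, $\beta_{s,0}=0$. It remains to integrate in $t$.
\end{proof}

\subsection{Holomorphic spheres}
An almost complex structure $J$ is tamed by a symplectic form $\Omega$ if $\Omega(w,Jw)>0$ for $w\ne0$. The only result we take from Gromov--Witten theory is the following.

\begin{thm}\label{T:GW}
Let $(M,\Omega)$ be a closed symplectic manifold, let $\sigma$ be an area form on $S^2$, and let $\til J$ be an almost complex structure on $S^2\times M$ tamed by $\sigma+\Omega$. Then every point of $S^2\times M$ lies in the image of a $\til J$-holomorphic stable map of genus zero in the class $[S^2\times\mathrm{pt}]$.
\end{thm}

Indeed, for a product structure the stable maps in this class are the spheres $S^2\times\{y\}$, and they are regular. So the Gromov--Witten invariant of this class with one point constraint equals $1$. The invariant depends neither on the point nor on the tamed structure, and it vanishes if no stable map passes through the point. The argument goes back to Gromov \cite{Gro}. For the invariants of arbitrary closed symplectic manifolds, see \cite{FO,LT,Rua}, or the recent construction in \cite{HS}.

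We regard $S^2$ as the cylinder $\R\times\R/\Z$, with complex coordinate $z=s+it$, compactified by two points. For $R>0$, fix a $C^\infty$ function $\chi_R:\R\to[0,1]$ with compact support, equal to $1$ on $[-R,R]$ and monotone on each side of this interval.

\begin{lemma}\label{L:floer}
Let $(M,\Omega)$ be a closed symplectic manifold. Let $J_z$, $z\in S^2$, be a $C^\infty$ family of tamed almost complex structures, and let $W_t$, $t\in\R/\Z$, be a $C^\infty$ family of vector fields. For every $x\in M$ and $R>0$, there are a $C^\infty$ map $u:S^2\to M$ satisfying
\begin{equation}\label{E:floer}
\partial_tu=J_z\,\partial_su+\chi_R(s)\,W_t(u)
\end{equation}
and finitely many trees $b_i$ of $J_{z_i}$-holomorphic spheres, attached at points $u(z_i)$, such that
\begin{enumerate}
\item $[u]+\sum[b_i]=0$ in $H_2(M,\Z)$; and
\item either $x=u(0)$, or $x$ lies on a tree $b_i$ with $z_i=0$.
\end{enumerate}
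Moreover, suppose that $\eta$ is a closed $2$-form on $M$ and that $H\in C^\infty(\R/\Z\times M)$ satisfies $\eta(W_t,\partial_su)=dH_t(\partial_su)$ along $u$. Then
\begin{equation}\label{E:energy}
\int\eta(\partial_su,J_z\partial_su)\,ds\,dt+\sum_i\int_{b_i}\eta\ \le\ 2\max|H| .
\end{equation}
\end{lemma}
\begin{proof}
Define $\til J$ on $S^2\times M$ by requiring that it equal $J_z$ on $\{z\}\times M$, and that
\[
\til J\partial_s=\partial_t+\chi_RW_t,\qquad \til J(\partial_t+\chi_RW_t)=-\partial_s .
\]
It extends over the two poles because $\chi_R$ has compact support. It is block triangular, so it is tamed by $\sigma+\Omega$ when $\sigma$ is a large multiple of a positive area form. The projection to $S^2$ is holomorphic.

Apply Theorem \ref{T:GW} at the point $(0,x)$. Exactly one component of the stable map dominates $S^2$, and it has degree one. It is therefore the graph of a map $u$, and \eqref{E:floer} says that this graph is $\til J$-holomorphic. The other components form trees contained in fibers. This proves (1) and (2).

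By \eqref{E:floer},
\[
\eta(\partial_su,J_z\partial_su)=\eta(\partial_su,\partial_tu)+\chi_R\,\partial_s(H_t\circ u).
\]
Integrating by parts and using (1), we find that the left-hand side of \eqref{E:energy} equals $-\int\chi_R'(s)H_t(u)\,ds\,dt$. Since $\int|\chi_R'|\,ds=2$, the estimate follows.
\end{proof}

\subsection{Almost periodic orbits in a leaf}
The next proof adapts to foliations the argument of Gromov and Floer for the existence of a contractible periodic orbit, see \cite{Gro,Flo} and \cite[Section 9.1]{MS}. Pseudoholomorphic curves inside leaves have been used before, for instance in \cite{dPP}. Here Lemma \ref{L:closed} lets us work in the closed ambient manifold.

\begin{prop}\label{P:orbits}
Let $\G$ be a smooth Riemannian foliation on a compact K\"ahler manifold $Y$, and let $\eta$ be a closed $2$-form on $Y$ which is K\"ahler on every leaf. Let $H\in C^\infty(\R/\Z\times Y)$, and let $W_t$ be the vector field tangent to $\G$ such that $\eta(W_t,w)=dH_t(w)$ for all $w\in T_\G$. Then every leaf $L$ contains a sequence of $C^\infty$ loops $y_j:\R/\Z\to L$, contractible in $L$, such that
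\[
\int_0^1\big|\dot y_j(t)-W_t(y_j(t))\big|^2\,dt\longrightarrow0 ,
\]
where $|w|^2=\eta(w,Jw)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{L:floer} to $Y$ and a K\"ahler form on it, with $J_z=J$ and $x\in L$. By Lemma \ref{L:closed}, $\G$ has a closed transverse Hermitian form $\theta$. As $W_t$ lies in the kernel of $\theta$, equation \eqref{E:floer} gives
\[
\theta(\partial_su,\partial_tu)=\theta(\partial_su,J\partial_su)\ge0 .
\]
The form $\theta$ is also non-negative on the trees $b_i$, and its total integral vanishes by item (1) of the lemma. Hence $\partial_su$ and all the trees are tangent to $\G$. By \eqref{E:floer}, so is $\partial_tu$. The whole configuration is connected and contains $x$, so it lies in $L$.

Thus \eqref{E:energy} applies, and all its terms are non-negative. For $|s|\le R$ we have $|\partial_su|=|\partial_tu-W_t(u)|$. Consequently, for some $s\in[-R,R]$,
\[
\int_0^1|\partial_tu-W_t(u)|^2\,dt\le\frac{\max|H|}{R}.
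\]
The loop $u(s,\cdot)$ bounds a disc in $L$, because $u$ maps $S^2$ to $L$. Take $R=j$.
\end{proof}

\section{Riemannian foliations on compact K\"ahler manifolds}

\subsection{Uniformization}

\begin{thm}\label{T:main}
Let $\F$ be a smooth Riemannian foliation on a compact K\"ahler manifold $X$, and let $\til\F$ be its lift to the universal covering $\til X$.
\begin{enumerate}
\item For every leaf $L$ of $\F$, the morphism $\pi_1(L)\to\pi_1(X)$ is injective.
\item The leaves of $\til\F$ are the fibers of a holomorphic submersion $D:\til X\to T$ onto a simply connected complex manifold. The map $D$ is a locally trivial $C^\infty$ fiber bundle, and the induced action of $\pi_1(X)$ on $T$ preserves a complete K\"ahler metric.
\end{enumerate}
\end{thm}

When $\til X$ is compact, we obtain the following statement.

\begin{cor}\label{C:sc}
On a compact K\"ahler manifold with finite fundamental group, every smooth Riemannian foliation has compact leaves. If the manifold is simply connected, the foliation is a smooth fibration with simply connected fibers and base.
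\end{cor}

We prepare the proof. Fix a K\"ahler form $\omega$ and, by Lemma \ref{L:closed}, a closed transverse Hermitian form $\theta$. We use the notation of Section \ref{S:frames}. Identify $N$ with $T_\F^\perp$, and give $X$ the Riemannian metric which is defined by $\omega$ on $T_\F$, by $\theta$ on $T_\F^\perp$, and for which these two bundles are orthogonal. The charts $\varphi:U\to V$ are then Riemannian submersions.

Since $V$ is K\"ahler, its Chern connection is its Levi-Civita connection. By \eqref{E:orth}, the integral curve of $Z_{(v,0)}$ through $p$ therefore projects in $X$ to a horizontal lift of a geodesic. This lift is the geodesic of $X$ with initial velocity $p(v)$. Writing $\exp:N\to X$ for the restriction of the exponential map, and $E_v$ for the time one map of $Z_{(v,0)}$, we get
\begin{equation}\label{E:exp}
\pi(E_v(p))=\exp(p(v)).
\end{equation}
Let $\varepsilon>0$ be the injectivity radius of $X$. Both parts of Theorem \ref{T:main} come from the next statement.

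\begin{prop}\label{P:key}
Let $x\in X$ and $\nu\in N_x$ with $|\nu|<\varepsilon$. Let $\gamma$ be a path in a leaf from $\exp(\nu)$ to $x$. If the geodesic $t\mapsto\exp(t\nu)$ followed by $\gamma$ is contractible in $X$, then $\nu=0$ and $\gamma$ is contractible in its leaf.
\end{prop}
\begin{proof}
We may assume that $\gamma$ is $C^\infty$.

\smallskip
\emph{Step 1. Lifting the loop.} Choose $p\in P$ above $x$ and write $\nu=p(v)$. Let $\hat L$ be the leaf of $\G$ through $p$, and let $\hat\gamma$ be the lift of $\gamma$ to $\hat L$ which ends at $p$. By \eqref{E:exp}, it starts at $E_v(p)A$ for some $A\in U(q)$. Choose a path $A(\tau)$ from $1$ to $A$ in $U(q)$. Let $c$ be the loop at $p$ made of three pieces: the integral curve of $Z_{(v,0)}$ from $p$ to $E_v(p)$, the path $E_v(p)A(\tau)$, and $\hat\gamma$. We parametrize it so that it is $C^\infty$.

The class of $c$ lies in the kernel of $\pi_1(P)\to\pi_1(X)$, which is the image of $\pi_1(U(q))$. After changing the path $A(\tau)$, we may thus assume that $c$ is contractible in $P$. Let $c_s$ be a $C^\infty$ homotopy of loops based at $p$, with $c_0$ constant and $c_1=c$, which is independent of $s$ near $s=0$ and near $s=1$.

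\smallskip
\emph{Step 2. An isotopy of $P$.} Define $\xi(s,t)\in\C^q\oplus\mathfrak u(q)$ by
\begin{equation}\label{E:xi}
\partial_tc_s(t)-Z_{\xi(s,t)}(c_s(t))\in T_\G .
\end{equation}
Let $\Phi_{s,t}$ be the diffeomorphisms of $P$ determined by
\[
\Phi_{s,0}=\id,\qquad \partial_t\Phi_{s,t}=Z_{\xi(s,t)}\circ\Phi_{s,t},
\]
and put $\Phi_s=\Phi_{s,1}$. All these maps preserve $\G$, and $\Phi_0=\id$. Up to parametrization, $\xi(1,\cdot)$ equals $(v,0)$, $(0,A(\tau)^{-1}\dot A(\tau))$ and $0$ on the three pieces of $c$. Hence
\begin{equation}\label{E:Phi1}
\Phi_1(y)=E_v(y)A\qquad\text{for every }y\in P .
\end{equation}

By \eqref{E:xi}, for each $s$ the path
\[
\lambda_s(t)=\Phi_s\big(\Phi_{s,t}^{-1}(c_s(t))\big)
\]
is tangent to $\G$. It goes from $\Phi_s(p)$ to $p$, so $(s,t)\mapsto\lambda_s(t)$ maps the square into $\hat L$. The path $\lambda_0$ is constant, and $\lambda_1$ is a reparametrization of $\hat\gamma$. Therefore
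\begin{equation}\label{E:track}
s\mapsto\Phi_s(p)\text{ is a path in $\hat L$, homotopic in $\hat L$ to the inverse of $\hat\gamma$.}
\end{equation}
The vector field $W_s=(\partial_s\Phi_s)\circ\Phi_s^{-1}$ is foliate. By \eqref{E:track}, it is tangent to $\hat L$ at the point $\Phi_s(p)$, hence everywhere along $\hat L$. It is bounded and $\hat L$ is complete, so $\Phi_s(\hat L)=\hat L$ for all $s$.

\smallskip
\emph{Step 3. The isotopy is Hamiltonian on $\hat L$.} Define $C^\infty$ functions on $P$ by
\[
H_s\circ\Phi_s=\int_0^1\eta(\partial_s\Phi_{s,t},\partial_t\Phi_{s,t})\,dt .
\]
Because of \eqref{E:orth}, Lemma \ref{L:transport} applies to the restrictions of the maps $\Phi_{s,t}$ to $\hat L$. It gives $\eta(W_s,w)=dH_s(w)$ for every vector $w$ tangent to $\hat L$.

The function $H_s$ vanishes for $s$ near $0$ and $1$, so $H$ is a $C^\infty$ function on $\R/\Z\times P$. Extend it to $\R/\Z\times Y$, with $Y$ as in Lemma \ref{L:Y}. Proposition \ref{P:orbits} provides loops $y_j$ in $\hat L$, contractible in $\hat L$, such that $\dot y_j(s)-W_s(y_j(s))$ tends to zero in $L^2$. Set
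\[
z_j(s)=\Phi_s^{-1}(y_j(s)),\qquad 0\le s\le1 .
\]
This is a path in $\hat L$ from $y_j(0)$ to $\Phi_1^{-1}(y_j(0))$, with velocity $d\Phi_s^{-1}(\dot y_j-W_s(y_j))$. Since $P$ is compact, its length tends to zero.

\smallskip
\emph{Step 4. Conclusion.} An accumulation point $p'\in P$ of the sequence $y_j(0)$ is a fixed point of $\Phi_1$. By \eqref{E:exp} and \eqref{E:Phi1}, $\exp(p'(v))=\pi(p')$. As $|v|<\varepsilon$, we get $v=0$. Then $p'A=p'$, so $A=1$ and $\Phi_1=\id$.

It follows that $z_j$ is a loop. For large $j$ it is short enough to lie in a contractible plaque, so it is freely homotopic in $\hat L$ to the constant loop at $p$. Consequently, $y_j(s)=\Phi_s(z_j(s))$ is freely homotopic in $\hat L$ to the loop $\Phi_s(p)$. Since $y_j$ is contractible, \eqref{E:track} shows that $\hat\gamma$ is contractible in $\hat L$. Hence $\gamma$ is contractible in its leaf.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
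Item (1) is the case $\nu=0$ of Proposition \ref{P:key}.

For item (2), lift the metric and the map $\exp$ to $\til X$. All loops in $\til X$ are contractible, so the proposition gives the following.
\begin{equation}\label{E:simple}
\text{If $\nu\in N_y$, $|\nu|<\varepsilon$, and $\exp(\nu)$ is in the leaf of $\til\F$ through $y$, then $\nu=0$.}
\end{equation}
Let $T$ be the leaf space of $\til\F$, and let $D:\til X\to T$ be the quotient map, which is open.

Every point of $\til X$ has a neighborhood $U'$, inside a chart $\varphi:U\to V$, with the following property. For $y,y'\in U'$, the points $\varphi(y)$ and $\varphi(y')$ are joined by a minimizing geodesic of length less than $\varepsilon$, whose horizontal lift starting at $y$ stays in $U$. This lift ends in the plaque of $y'$. By \eqref{E:simple}, $y$ and $y'$ lie in the same leaf if, and only if, $\varphi(y)=\varphi(y')$. So the open sets $\varphi(U')$ form an atlas of $T$. The changes of coordinates are holonomy maps, hence holomorphic. We also see that the leaves of $\til\F$ are closed.

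To prove that $T$ is Hausdorff, it suffices to check that lying in the same leaf is a closed relation. Let $y_j\to y$ and $y_j'\to y'$, with $y_j$ and $y_j'$ in the same leaf, and let $L$ be the leaf through $y$. As above, for large $j$ there are $\nu_j\in N_{y_j}$ with $|\nu_j|\to0$ and $\exp(\nu_j)\in L$. Transport $\nu_j$ by holonomy along a path in the leaf, to obtain $\nu_j'\in N_{y_j'}$ of the same norm. The maps $E_v$ preserve $\G$, so \eqref{E:exp} shows that $\exp(\nu_j')\in L$. These points converge to $y'$, and $L$ is closed. Thus $y'\in L$.

We have shown that $T$ is a complex manifold and that $D$ is a holomorphic submersion. The lift of $\theta$ descends to a K\"ahler form on $T$, invariant by $\pi_1(X)$, for which $D$ is a Riemannian submersion. By a theorem of Hermann \cite{Her}, a Riemannian submersion with complete total space has complete base and is a locally trivial bundle. Finally, $T$ is simply connected because $\til X$ is and the fibers are connected.
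\qed

\begin{remark}
The transverse metric cannot be dispensed with. In codimension one, $T$ is $\Pj^1$, $\C$ or the disc, so the existence of $D$ makes $\F$ transversely projective. In \cite[Section 4]{FMP} there are smooth turbulent foliations on projective surfaces which are not transversely projective.
\end{remark}

\section{Fibrations}

\subsection{The leaf space is good}
A complex orbifold is \emph{good} if it is the quotient of a complex manifold by a properly discontinuous group of automorphisms.

\begin{thm}\label{T:compact}
Let $\F$ be a smooth foliation on a compact K\"ahler manifold $X$. Assume that all the leaves are compact, or that one leaf is compact with finite holonomy. Then the leaf space $B$ is a good orbifold. More precisely, $B=T/\Gamma$ for a simply connected K\"ahler manifold $T$, and there is a Galois \'etale covering $X'\to X$ with group $\Gamma$ on which the leaves are the fibers of a proper holomorphic submersion $X'\to T$.
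\end{thm}
\begin{proof}
By Example \ref{E:compact}, Theorem \ref{T:main} applies. Let $\Gamma$ be the image of $\pi_1(X)$ in $\Aut(T)$. The fibers of the natural map $T\to B$ are the orbits of $\Gamma$.

Let $\Sigma$ be a small connected transversal at a point $x$, invariant by the finite holonomy group $G$ of the leaf through $x$, so that $\Sigma\to\Sigma/G\subset B$ is an orbifold chart. Lift $\Sigma$ to $\til X$ and use $D$ to identify it with an open subset of $T$. The holonomy of a loop in the leaf is induced on $\Sigma$ by the corresponding deck transformation. Hence $G$ is identified with a subgroup of $\Gamma$.

Conversely, let $g\in\Gamma$ be such that $\Sigma\cap g^{-1}\Sigma\neq\emptyset$. Then $g$ maps each point of this open set to a point of its $G$-orbit. So $g$ coincides with an element of $G$ on a non-empty open set, and therefore on $T$. It follows that, above $\Sigma/G$, the map $T\to B$ is a disjoint union of copies of $\Sigma\to\Sigma/G$, indexed by $\Gamma/G$. Thus $\Gamma$ is properly discontinuous and $B=T/\Gamma$ as orbifolds.

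Let $X'$ be the quotient of $\til X$ by the kernel of $\pi_1(X)\to\Gamma$. The map $D$ descends to a $\Gamma$-equivariant submersion $X'\to T$ with connected fibers. It is proper, since $\Gamma$ acts cocompactly on $X'$ and properly on $T$.
\end{proof}

\subsection{Quasi-smooth fibrations over curves}
Following \cite{FMP}, a proper fibration $f:X\to B$ over a smooth curve is quasi-smooth if every fiber is of the form $n_bL_b$, with $L_b$ smooth and irreducible. Its orbifold base is $B$ with multiplicity $n_b$ at $b$.

\begin{cor}\label{C:FMP}
Let $X$ be a compact K\"ahler manifold of any dimension, and let $f:X\to B$ be a quasi-smooth fibration over a curve. Then the orbifold base of $f$ is good, the foliation defined by $f$ is transversely projective, and it becomes a smooth fibration on a finite \'etale covering of $X$.
\end{cor}
\begin{proof}
The holonomy group of $L_b$ is cyclic of order $n_b$, so the orbifold base is the leaf space. It is good by Theorem \ref{T:compact}. The curve $T$ is $\Pj^1$, $\C$ or the disc, and $\Gamma\subset\Aut(T)\subset\Aut(\Pj^1)$. The local determinations of $D$ thus form a transversely projective atlas. By Selberg's lemma, the finitely generated linear group $\Gamma$ has a torsion free subgroup $\Gamma_0$ of finite index. It acts freely on $T$, and $X'/\Gamma_0\to T/\Gamma_0$ is a smooth fibration.
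\end{proof}

\begin{remark}
In any codimension, a finite covering suffices if $\Gamma$ is residually finite, because the stabilizers of points of $T$ fall into finitely many conjugacy classes of finite groups. Our argument does not decide whether a finite covering always suffices.
\end{remark}

Without the K\"ahler assumption there is no restriction at all on the leaf space. The following construction extends the examples on Hopf surfaces given in \cite{FMP}.

\begin{example}[Arbitrary leaf spaces]
Every compact effective complex orbifold $B$ is the leaf space of a smooth foliation with compact leaves on a compact complex manifold.
\end{example}
\begin{proof}
Let $q=\dim B$. The bundle $Q$ of holomorphic frames of $B$ is a complex manifold. The group $\mathrm{GL}_q(\C)$ acts on it properly, with finite stabilizers and with quotient orbifold $B$. Let $\Lambda\subset\mathrm{GL}_q(\C)$ be a torsion free cocompact discrete subgroup, for instance the product of the homotheties $2^{\Z}$ with such a subgroup of $\mathrm{SL}_q(\C)$, see \cite{Bor}. Then $Q/\Lambda$ is a compact complex manifold, and the images of the orbits are the leaves of the required foliation.
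\end{proof}

\section{Moduli of polarized manifolds}

\subsection{Uniformization of the moduli stack}
A polarized manifold is a pair $(M,\mathcal L)$, where $M$ is a complex projective manifold and $\mathcal L\in\mathrm{Pic}(M)$ is ample. In a family, the polarization is a section of the relative Picard scheme. Being uniruled is an open and closed condition in smooth families \cite[IV.1.10]{Kol}. The non-uniruled polarized manifolds with given Hilbert polynomial form a Deligne--Mumford stack, which is of finite type by \cite{Mat} and separated by \cite{MM}. It may be singular and non-reduced.

\begin{thm}\label{T:moduli}
Let $\M$ be a connected component of the moduli stack of polarized non-uniruled manifolds. Then
\[
\M^{\mathrm{an}}\simeq[\mathcal T/\Gamma],
\]
where $\mathcal T$ is a simply connected Hausdorff complex space and $\Gamma=\pi_1(\M^{\mathrm{an}})$ acts properly discontinuously on it. In particular, $\Aut(M,\mathcal L)$ injects into $\pi_1(\M^{\mathrm{an}})$ for every point $(M,\mathcal L)$ of $\M$.
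\end{thm}

As before, we show that an automorphism which is trivial in the fundamental group is Hamiltonian. This time the existence of a fixed point is not enough, and we need to know more about Hamiltonian automorphisms.

\subsection{Hamiltonian automorphisms of finite order}
Polterovich \cite{Pol} proved that symplectically aspherical manifolds have no non-trivial Hamiltonian diffeomorphisms of finite order. Atallah and Shelukhin \cite{AS} did the same for Calabi--Yau and negative monotone manifolds. Recently Bai, Shelukhin, Wilkins and Xu \cite{BSWX} showed, using quantum Steenrod powers, that any closed symplectic manifold with such a diffeomorphism is geometrically uniruled. The last assertion below is a case of their theorem. For holomorphic maps it has a short proof from Lemma \ref{L:floer}, which we give.

\begin{prop}\label{P:torsion}
Let $g$ be a holomorphic automorphism of finite order of a compact K\"ahler manifold $(M,\omega)$. If $g$ is a Hamiltonian diffeomorphism, then every point of $M$ is fixed by $g$ or is joined to a fixed point by a chain of rational curves. In particular, if $M$ is not uniruled, then $g=\id$.
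\end{prop}
\begin{proof}
Let $m$ be the order of $g$. Write $g=\phi_1$, where $\phi_t$ is the flow of the Hamiltonian vector field $W_t$ of a function $H\in C^\infty(\R/\Z\times M)$. Then $\phi_{t+1}=\phi_t\circ g$. Since $g$ is holomorphic, the $\omega$-compatible structures $(\phi_t)_*J$ are $1$-periodic in $t$. The space of compatible structures is contractible, so for every $R$ there is a family $J_z$ of compatible structures with $J_{s+it}=(\phi_t)_*J$ for $|s|\le R$.

Let $x\in M$. Apply Lemma \ref{L:floer} with $\eta=\omega$, and put $C=2\max|H|$. For $|s|<R$ and $t\in\R$, set $f_R(s,t)=\phi_t^{-1}(u(s,t))$. By \eqref{E:floer}, $f_R$ is holomorphic, and $f_R(s,t+1)=g^{-1}f_R(s,t)$. So $f_R$ is a holomorphic function of $w=e^{2\pi(s+it)/m}$ on an annulus, with
\begin{equation}\label{E:equiv}
f_R(e^{2\pi i/m}w)=g^{-1}f_R(w).
\end{equation}
These annuli exhaust $\C^*$ as $R\to\infty$. By \eqref{E:energy}, $f_R$ has area at most $mC$. Since $J_z=J$ at $z=0$, the point $x$ equals $f_R(1)$ or is joined to it by a tree of rational curves of area at most $C$.

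We now use Gromov's compactness theorem \cite[Chapters 4 and 5]{MS}. Along a sequence $R\to\infty$, the maps $f_R$ converge, locally uniformly outside a finite set, to a holomorphic map $f:\C^*\to M$ of finite area. The points $f_R(1)$ converge to a point $x'$, which equals $f(1)$ or is joined to it by a tree of rational bubbles. The trees joining $x$ to $f_R(1)$ converge to a tree, possibly reduced to a point, joining $x$ to $x'$.

Having finite area, $f$ extends holomorphically to $\Pj^1$. By \eqref{E:equiv}, $f(0)$ is fixed by $g$. This proves the first assertion. If $g\ne\id$, every point outside a proper analytic subset lies on a rational curve, so $M$ is uniruled.
\end{proof}

\subsection{Loops in the Hilbert scheme}

\begin{lemma}\label{L:hilb}
Let $M\subset\Pj^n$ be a projective manifold, and let $g_t$ be a $C^\infty$ path in $\mathrm{PU}(n+1)$ from the identity to an element $g$ with $g(M)=M$. Assume that the loop $t\mapsto g_t(M)$ is contractible in the open subset of the Hilbert scheme which parametrizes submanifolds. Then $g|_M$ is Hamiltonian for the Fubini--Study form $\omega$.
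\end{lemma}
\begin{proof}
We may assume that $g_t$ is stationary near $t=0$ and $t=1$. Let $M_{s,t}$, $(s,t)\in[0,1]^2$, be a continuous family with $M_{s,t}=g_t(M)$ for $s$ near $1$, and $M_{s,t}=M$ near the other three sides.

The universal family is smooth and proper. So $M_{s,t}$ is given, locally in $(s,t)$, by a section of the normal bundle in a fixed tubular neighborhood, and this section depends continuously on $(s,t)$ in the $C^\infty$ topology. Smoothing these sections successively over a finite covering of the square, we approximate the family, without changing it near the boundary, by a $C^\infty$ family of real submanifolds. Being symplectic is an open condition, so we may assume that $M_{s,t}$ is a $C^\infty$ family of symplectic submanifolds.

Let $\Psi_{s,t}:M\to M_{s,t}$ be the symplectic parallel transport in the direction of $t$. Thus $\Psi_{s,0}=\id$ and $\partial_t\Psi_{s,t}$ is $\omega$-orthogonal to $M_{s,t}$. We have $\Psi_{0,1}=\id$, and by Lemma \ref{L:transport} the isotopy $s\mapsto\Psi_{s,1}$ of $M$ is Hamiltonian.

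The maps $g_t^{-1}\circ\Psi_{1,t}$ also form an isotopy of $M$ starting at the identity. Its velocity is the sum of a vector field $\omega$-orthogonal to $M$ and of the vector field on $\Pj^n$ which generates $g_t^{-1}$. The latter is Hamiltonian, and the restriction to $M$ of its Hamiltonian function generates our isotopy. So both $\Psi_{1,1}$ and $g^{-1}\circ\Psi_{1,1}$ are Hamiltonian diffeomorphisms of $M$, and hence so is $g|_M$.
\end{proof}

\subsection{Proof of Theorem \ref{T:moduli}}
By \cite{Mat}, there is an integer $k$ such that $\mathcal L^{\otimes k}$ is very ample and has no higher cohomology for every $(M,\mathcal L)$ in $\M$. Put $n+1=h^0(M,\mathcal L^{\otimes k})$ and $G=\mathrm{PGL}_{n+1}(\C)$. The embeddings given by $\mathcal L^{\otimes k}$ define a morphism
\[
\M\longrightarrow[\Hi/G]
\]
which is injective on automorphism groups. Here $\Hi$ is a connected component of the open subscheme of the Hilbert scheme which parametrizes non-uniruled submanifolds spanning $\Pj^n$. From now on we work in the analytic category.

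The image of $\pi_1(G)$ in $\pi_1(\Hi)$ is central. Let $\Hi'\to\Hi$ be the covering associated with this subgroup. The action of $G$ lifts to $\Hi'$, and we claim that the lifted action is free.

Let $g\in G$ fix a point of $\Hi'$ above $[M]$. Then $g(M)=M$, and for any path $g_t$ from $1$ to $g$ the class of the loop $g_t(M)$ comes from $\pi_1(G)$. After changing the path, this loop is contractible in $\Hi$. The stabilizer of $M$ in $G$ is a linear algebraic group. It acts faithfully on $M$, since $M$ is connected and spans $\Pj^n$. It is finite, since otherwise the orbits of a subgroup $\mathbb G_a$ or $\mathbb G_m$ would make $M$ uniruled. So $g\in\mathrm{PU}(n+1)$ for a suitable Hermitian form. The inclusion $\mathrm{PU}(n+1)\subset G$ is a homotopy equivalence, and we may deform $g_t$ to a $C^\infty$ path in $\mathrm{PU}(n+1)$ with the same ends. By Lemma \ref{L:hilb}, $g|_M$ is Hamiltonian. By Proposition \ref{P:torsion}, $g|_M=\id$. Hence $g=1$, as claimed.

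The pull-back of the covering $[\Hi'/G]\to[\Hi/G]$ is thus a covering of $\M^{\mathrm{an}}$ whose points have no non-trivial automorphisms. A separated analytic Deligne--Mumford stack with this property is a Hausdorff complex space. Let $\mathcal T$ be the universal covering of one of its connected components. It is the universal covering of $\M^{\mathrm{an}}$, so $\M^{\mathrm{an}}\simeq[\mathcal T/\Gamma]$ with $\Gamma=\pi_1(\M^{\mathrm{an}})$. The action is proper because $\M$ is separated, and its stabilizers are the groups $\Aut(M,\mathcal L)$.
\qed

\begin{thebibliography}{99}

\bibitem{AS} M.~S. Atallah and E.~Shelukhin, \emph{Hamiltonian no-torsion}, Geom. Topol. \textbf{27} (2023), 2833--2897.

\bibitem{BSWX} S.~Bai, E.~Shelukhin, N.~Wilkins, and G.~Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960, 2026.

\bibitem{Bor} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

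\bibitem{Bru} M.~Brunella, \emph{Feuilletages holomorphes sur les surfaces complexes compactes}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{30} (1997), 569--594.

\bibitem{Cat} F.~Catanese, \emph{A superficial working guide to deformations and moduli}, arXiv:1106.1368, 2011.

\bibitem{CT} B.~Claudon and F.~Touzet, \emph{Structure of K\"ahler foliations with negative transverse Ricci curvature}, arXiv:2301.06473, 2023.

\bibitem{dPP} \'A.~del Pino and F.~Presas, \emph{The foliated Weinstein conjecture}, Int. Math. Res. Not. (2018), no.~16, 5148--5177.

\bibitem{Dru} S.~Druel, \emph{Transversely projectively flat foliations}, arXiv:2609.06642, 2026.

\bibitem{DPPT} S.~Druel, J.~V. Pereira, B.~Pym, and F.~Touzet, \emph{A global Weinstein splitting theorem for holomorphic Poisson manifolds}, Geom. Topol. \textbf{26} (2022), 2831--2853.

\bibitem{EMS} R.~Edwards, K.~Millett, and D.~Sullivan, \emph{Foliations with all leaves compact}, Topology \textbf{16} (1977), 13--32.

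\bibitem{FMP} G.~Fazoli, C.~Melo, and J.~V. Pereira, \emph{Transversely projective structures on smooth foliations on surfaces}, arXiv:2405.02273, 2024.

\bibitem{Flo} A.~Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. \textbf{120} (1989), 575--611.

\bibitem{FO} K.~Fukaya and K.~Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology \textbf{38} (1999), 933--1048.

\bibitem{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{GLS} V.~Guillemin, E.~Lerman, and S.~Sternberg, \emph{Symplectic fibrations and multiplicity diagrams}, Cambridge University Press, 1996.

\bibitem{Her} R.~Hermann, \emph{A sufficient condition that a mapping of Riemannian manifolds be a fibre bundle}, Proc. Amer. Math. Soc. \textbf{11} (1960), 236--242.

\bibitem{HS} A.~Hirschi and M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. (N.S.) \textbf{30} (2024).

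\bibitem{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LMP} F.~Lalonde, D.~McDuff, and L.~Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. \textbf{135} (1999), 369--385.

\bibitem{LT} J.~Li and G.~Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds}, Topics in symplectic $4$-manifolds, International Press, 1998, pp.~47--83.

\bibitem{Mat} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

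\bibitem{Mol} P.~Molino, \emph{Riemannian foliations}, Progr. Math., vol.~73, Birkh\"auser, 1988.

\bibitem{MN} S.~Mukai and Y.~Namikawa, \emph{Automorphisms of Enriques surfaces which act trivially on the cohomology groups}, Invent. Math. \textbf{77} (1984), 383--397.

\bibitem{Per} J.~V. Pereira, \emph{Global stability for holomorphic foliations on Kaehler manifolds}, Qual. Theory Dyn. Syst. \textbf{2} (2001), 381--384.

\bibitem{Pie} A.~Pieloch, \emph{Sections and unirulings of families over $\mathbb P^1$}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem{Pol} L.~Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. \textbf{150} (2002), 655--686.

\bibitem{Rua} Y.~Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. \textbf{23} (1999), 161--231.

\end{thebibliography}
\end{document}
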